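\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Gev}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\Or}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Optimal Gevrey exponents on Carnot groups]
{Exact lifting and optimal Gevrey exponents for sub-Laplacians on Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A sub-Laplacian on a Carnot group of step $s$ is hypoelliptic in the Gevrey class of order $s$. We ask for the best order. Let $\kappa$ be the largest $k$ such that $[X,V_{k-1}]\ne V_k$ for some horizontal $X\neq0$. We prove that the best order is $\kappa$ whenever $\kappa>s/2$, and that it is $\max\{\kappa,s/2\}$ on every metabelian group. We also show that, on an arbitrary Carnot group, the order $s$ is optimal if and only if $\kappa=s$. The proofs view the group as an exact lift of a smaller system and use the added variables as complex spectral parameters. As an application, the group of step $2k$ that lifts the hypersurface $\operatorname{Im}w=|z|^{2k}/2k$ has optimal order $k+1$.
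\end{abstract}

\maketitle

\section{\bf Introduction: background and main results}

Solutions of a sum of squares of analytic H\"ormander vector fields are smooth. In general they are not analytic, and their precise regularity is known only for particular operators. We study this question on the model spaces of the theory. Let $G$ be a Carnot group of step $s$, with Lie algebra $\g=V_1\oplus\dots\oplus V_s$. Let $X_1,\dots,X_m$ be a basis of $V_1$, regarded as left-invariant vector fields, and let
$$L=-\sum_{j=1}^mX_j^2 .$$
For $\sigma\ge1$, the Gevrey class $\Gev^\sigma(U)$ consists of the smooth functions satisfying $|\partial^\alpha u|\le C^{|\alpha|+1}|\alpha|!^{\sigma}$ on each compact subset of $U$. We call $L$ \emph{$\Gev^\sigma$-hypoelliptic} if $Lu\in\Gev^\sigma(U)$ implies $u\in\Gev^\sigma(U)$, for every open set $U$ and every distribution $u$. The problem is to decide for which $\sigma$ this holds.

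Derridj and Zuily \cite{DZ} proved that it holds for $\sigma\ge s$. In step two the answer is classical. If $[X,V_1]=V_2$ for all $X\in V_1\setminus\{0\}$, that is, if $G$ is a M\'etivier group, then $L$ is analytic hypoelliptic \cite{Me}. Otherwise the example of Baouendi and Goulaouic \cite{BG} shows that $2$ is optimal. In higher step, Helffer \cite{He} reduced the construction of irregular solutions to a nonlinear eigenvalue problem. This problem was solved for the Engel and model filiform groups \cite{PR,Ch1}, and for certain operators $-\Delta+(P(x)-\lambda)^2$ with $P$ elliptic \cite{CHL,HRW,AR}. In all these cases the exponent obtained is the step. Outside the group setting, smaller optimal exponents are known for special operators \cite{Ch2,BT}; see \cite{BM} for recent work in two variables.

The closest earlier work is that of Chanillo \cite{Cha}. His standing hypothesis holds in particular when $G$ is \emph{metabelian}, meaning that $[\g,\g]$ is abelian. He attached a Schr\"odinger equation to a non-symplectic stratum, and showed that a solution of suitable growth gives a solution of $Lu=0$ whose Gevrey order is a ratio of two layer indices. He obtained such solutions in special cases and left the general case open.

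Our results are expressed through one integer. With $V_0=\{0\}$, put
$$\kappa=\max\big\{1\le k\le s:\ [X,V_{k-1}]\ne V_k\ \text{ for some } X\in V_1\setminus\{0\}\big\}.$$

\begin{theorem}\label{main1}
Let $G$ be any Carnot group and $L$ any sub-Laplacian on $G$.
\begin{enumerate}
\item If $1\le\sigma<\kappa$, then $L$ is not $\Gev^\sigma$-hypoelliptic.
\item If $\sigma\ge\max\{\kappa,\lfloor s/2\rfloor+1\}$, then $L$ is $\Gev^\sigma$-hypoelliptic.
\end{enumerate}
In particular, the optimal exponent is $\kappa$ whenever $\kappa>s/2$.
\end{theorem}

On metabelian groups the answer is complete, and a second obstruction appears.

\begin{theorem}\label{main2}
Let $G$ be a metabelian Carnot group and $\sigma\geq1$. Then $L$ is $\Gev^\sigma$-hypoelliptic if and only if
$$\sigma\ge\max\{\kappa,\ s/2\}.$$
\end{theorem}

These theorems go beyond the results above in two ways. First, they give regularity below the step, by as much as a factor of two. To our knowledge no such gain was known on any group of step at least three. Second, the lower bounds are sharp and require no ellipticity, no positivity of a potential and no restriction on the dimension.

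Our starting point is the exact lifting of Chang, Li, Ottazzi and Wu \cite{CLOW}; see \cite{RS,F2} for earlier lifting theorems. They lift the horizontal vector fields of $\partial\Omega_k=\{\operatorname{Im}w=|z|^{2k}/2k\}$, $k\ge2$, to a Carnot group $G_k$ of step $2k$. There is no remainder, and in their coordinates the coefficients of the lifted fields do not depend on the added variables. We use these coordinates on a general group. A Fourier transform in the added variables then turns $L$ exactly into a family of magnetic operators, and we study this family for complex values of the dual variables. For the groups $G_k$ themselves we obtain part (2) of the following statement.

\begin{corollary}\label{cor}
\begin{enumerate}
\item On any Carnot group, the Derridj--Zuily exponent $s$ is optimal if and only if $\kappa=s$.
\item On $G_k$ the optimal exponent is $k+1$.
\item For each $s\ge6$ there is a Carnot group of step $s$ with two generators whose optimal exponent is $s/2$.
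\end{enumerate}
\end{corollary}

We compare the proofs with earlier arguments. The upper bound uses Agmon weights, as in \cite{HN} for polynomial magnetic fields; see also \cite{GS}. The new ingredient is a uniform lower bound for the Agmon length of horizontal curves (Proposition \ref{length}). The correction of coordinates in its proof is in the spirit of Tartakoff's localization \cite{Ta}. For the lower bound, the idea of detecting nonlinear eigenvalues by a trace comes from \cite{CHL,HRW}. Those papers evaluate the trace in a single representation. We combine all representations into an integral over a conjugacy class (Lemma \ref{orbital}), and this integral is nonzero because the heat kernel is positive.

One case is not settled here. If $G$ is not metabelian and $\kappa\le s/2$, Theorem \ref{main1} only places the optimal exponent between $\kappa$ and $\lfloor s/2\rfloor+1$.

\section{\bf Preliminaries on Carnot groups}

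We identify $G$ with $\g$ through $\exp$ and use Lebesgue measure. We give $\g$ an inner product for which the layers are orthogonal and the $X_j$ are orthonormal. We write $\delta_r$ for the dilations, $Q$ for the homogeneous dimension, $d$ for the Carnot--Carath\'eodory distance, $B(g,r)$ for its balls, and $\|g\|=d(e,g)$. For a covector $\xi$ defined on a sum of layers, put
$$\xi^n=\xi|_{V_n},\qquad \rho(\xi)=\sum_n|\xi^n|^{1/n},\qquad\langle\xi\rangle=(1+|\xi|^2)^{1/2}.$$
Solutions of $Lu=0$ are called harmonic.

We recall three facts from \cite{F1,FS}. The heat kernel $p_t$ is a nonnegative Schwartz function, with $p_1(e)>0$ and $p_t=t^{-Q/2}p_1\circ\delta_{t^{-1/2}}$. If $s\ge2$, then $L$ has a locally integrable fundamental solution $\Gamma$. Finally,
\begin{equation}\label{folland}
\|Zf\|_2\le C|Z|\,\|L^{n/2}f\|_2,\qquad Z\in V_n,\ f\in\mathcal S(G).
\end{equation}

\begin{lemma}\label{kappa1}
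We have $\kappa=1$ if and only if $G$ is abelian or a M\'etivier group.
\end{lemma}
\begin{proof}
For $s\le2$ this is the definition. Let $s\ge3$, and suppose that $[X,V_1]=V_2$ for all horizontal $X\ne0$. Then $\dim V_2<m$. So for $0\neq\ell\in V_3^*$ the map $X\mapsto\ell\circ\ad X$ from $V_1$ to $V_2^*$ has a kernel, and $\kappa\ge3$.
\end{proof}

\subsection{Gevrey classes}
We use the microlocal form of the Derridj--Zuily theorem. Here $WF_r$ is the Gevrey wave front set of order $r$.

\begin{theorem}[\cite{ABC}]\label{ABC}
Let $P$ be a sum of squares of real analytic real vector fields. Suppose that $r$ is the least length of a commutator of these fields whose symbol does not vanish at $(x,\xi)$. If $(x,\xi)\notin WF_r(Pu)$, then $(x,\xi)\notin WF_r(u)$.
\end{theorem}

\begin{lemma}\label{harm}
Let $s\ge2$ and $\sigma>1$. If all harmonic functions on open subsets of $G$ belong to $\Gev^\sigma$, then $L$ is $\Gev^\sigma$-hypoelliptic.
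\end{lemma}
\begin{proof}
Let $Lu=f\in\Gev^\sigma(U)$. Let $\chi\in\Gev^\sigma$ have compact support in $U$ and equal $1$ near a given point. The function $v(g)=\int(\chi f)(gh^{-1})\Gamma(h)\,dh$ is in $\Gev^\sigma$, because $g\mapsto(\chi f)(gh^{-1})$ satisfies Gevrey bounds locally uniformly in $h$. Since $Lv=\chi f$, the function $u-v$ is harmonic near the point.
\end{proof}

The next lemma is a standard scaling argument.

\begin{lemma}\label{liouville}
Suppose that all harmonic functions on open subsets of $G$ belong to $\Gev^\sigma$. Let $Z\in V_k$ and $\tau\in\R\setminus\{0\}$. Let $u\neq0$ be harmonic on $G$, with $Zu=i\tau u$ and $\|u\|_{L^2(B(e,R))}\le Ce^{CR^w}$ for $R\ge1$. Then $\sigma\ge k/w$.
\end{lemma}
\begin{proof}
The harmonic functions in $L^2(B(e,1))$ form a Banach space, on which the functionals $v\mapsto Z^pv(e)$ are continuous. By Baire's theorem, $|Z^pv(e)|\le C^{p+1}p!^\sigma\|v\|_2$ with $C$ independent of $v$ and $p$. Apply this to $v(h)=u(g\,\delta_Rh)$, where $u(g)\ne0$. For large $R$ we get
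$$|u(g)|\le C\,\big(Cp^\sigma|\tau|^{-1}R^{-k}\big)^p\,e^{C'R^w}.$$
With $p=\lfloor cR^{k/\sigma}\rfloor$ and $c$ small, the right side is at most $C\exp(-p+C'R^w)$. If $k/\sigma>w$, this tends to $0$ as $R\to\infty$, a contradiction.
\end{proof}

\subsection{Unipotent actions and determinants}\label{unip}
Let a simply connected nilpotent Lie group act unipotently on a vector space, and fix a basis in which the action is triangular. By the Chevalley--Rosenlicht theorem \cite[\S3.1]{CG}, stabilizers are connected, and each orbit is a polynomial graph over a coordinate subspace. This subspace is spanned by the \emph{jump} coordinates, those at which the dimension of the projected orbit increases. Lebesgue measure on it is an invariant measure on the orbit, which is therefore tempered. Integrals over orbits always refer to invariant measures.

Let $S^q$ be the Schatten class, with $q\geq2$ an integer. The regularized determinant $\det_q(1+K)$ is holomorphic on $S^q$ and vanishes exactly when $1+K$ is not injective. It satisfies $|\det_q(1+K)|\le\exp(C\|K\|_q^q)$ and
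\begin{equation}\label{dlog}
d\log\det\nolimits_q(1+K)=\Tr\Big[\Big((1+K)^{-1}-\sum_{l=0}^{q-2}(-K)^l\Big)dK\Big];
\end{equation}
see \cite[Chapter 9]{Si}.

\section{\bf Lifting coordinates and the Agmon length}\label{sec:lift}

\subsection{The magnetic operators}
Fix $2\le\nu\le s$ such that the ideal $\fa=V_\nu\oplus\dots\oplus V_s$ is abelian, and let $\bar G=G/\exp\fa$. As in \cite[Section 3]{CLOW}, we use the coordinates
$$(y,a)\mapsto\exp(a)\exp(y),\qquad y\in V_1\oplus\dots\oplus V_{\nu-1},\quad a\in\fa .$$
They are polynomial and compatible with the dilations, and Haar measure is $dy\,da$. The variable $y$ is an exponential coordinate on $\bar G$.

Left multiplication by $\exp\fa$ is translation in $a$. Hence the coefficients of left-invariant fields do not depend on $a$:
\begin{equation}\label{lift}
X_j=\bar X_j+\partial_{A_j(y)},\qquad Z=\partial_{\Ad(\exp y)Z}\quad(Z\in\fa).
\end{equation}
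Here $\bar X_j$ is the image of $X_j$ on $\bar G$, each $A_j$ is an $\fa$-valued polynomial, and $\partial_b$ is the derivative in $a$ along $b$. Thus $X_j$ is an exact lift of $\bar X_j$. For a complex covector $\zeta$ on $\fa$, put
$$\Pi_j^\zeta=-i\bar X_j+\zeta(A_j),\qquad H_\zeta=\sum_j(\Pi_j^\zeta)^2 .$$
Then $L(e^{i\zeta(a)}u(y))=e^{i\zeta(a)}H_\zeta u(y)$.

For real $\omega\in\fa^*$ let $\omega_g=\omega\circ\Ad(g)|_\fa$. It depends only on the coordinate $y$ of $g$, so we also write $\omega_y$. We have $(\omega_g)_h=\omega_{gh}$ and $X_j\omega_g=\omega_g\circ\ad X_j$.

\begin{lemma}\label{FP}
There is $C$ such that, for all $\omega\in\fa^*$ and $u\in C_c^\infty(\bar G)$,
$$\int\rho(\omega_y)^2|u(y)|^2\,dy\le C\sum_j\|\Pi_j^\omega u\|_2^2 .$$
\end{lemma}
\begin{proof}
Let $Z\in V_n\subset\fa$ be a unit vector. By \eqref{folland} and the Heinz inequality, $\||Z|^{1/n}f\|_2^2\le C\sum_j\|X_jf\|_2^2$. After a Fourier transform in $a$, the operator $|Z|$ is multiplication by $|\omega_y(Z)|$. Take $f$ with Fourier transform $u(y)\beta(\omega)$, let $|\beta|^2$ tend to a point mass, and sum over a basis of $\fa$.
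\end{proof}

\subsection{A lower bound for the Agmon length}
Assume now that $\kappa\le\nu<s$, and let $\theta=1/(s-\nu)$. For a horizontal curve $\gamma$ in $G$ define
$$\mathcal L_\omega(\gamma)=\int_\gamma|\omega_g^\nu|^\theta ,$$
where the integral is with respect to arc length. The integrand can vanish on large sets, and $\gamma$ can oscillate very close to them. Nevertheless the following holds.

\begin{proposition}\label{length}
Let $\nu\le k\le s$ and $M,\varepsilon,\delta>0$. There is $c>0$ such that $\mathcal L_\omega(\gamma)\ge c$ whenever $|\omega|\le M$, $\max_{\nu\le n\le k}|\omega^n|\ge\varepsilon$, and $\gamma$ joins $e$ to a point $g_*$ with $\|g_*\|\ge\delta$.
\end{proposition}
\begin{proof}
Decrease $\delta$ so that $|\omega_g-\omega|\le\varepsilon/2$ on $B(e,2\delta)$. Stop $\gamma$ when it first reaches distance $\delta$ from $e$. For $k=\nu$ the claim is now clear, and we argue by induction on $k$. All constants below depend only on $M,\varepsilon,\delta$ and $G$. Put
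$$R(g)=\max_{\nu\le n<k}|\omega_g^n|^{1/(k-n)},$$
and let $r<\min\{1,\varepsilon,\delta/2\}$ be a small constant, to be fixed later.

Suppose that $R(g)\ge r$ at some point $g$ of $\gamma$. One endpoint of $\gamma$ is at distance at least $\delta/2$ from $g$. The induction hypothesis, applied to $\omega_g$ and to that arc translated by $g^{-1}$, gives the claim. So we may assume that $R<r$ on $\gamma$. Then $|\omega^k|\ge\varepsilon$, and $|\omega_g^k|\ge\varepsilon/2$ on $B(e,2\delta)$.

\emph{Corrected coordinates.} Define $T_g:V_1\to V_{k-1}^*$ by $T_gX=\omega_g^k\circ\ad X$. Since $k>\kappa$, compactness gives $|T_gX|\ge c|X|$ on $B(e,2\delta)$. Hence the left inverse $T_g^+=(T_g^*T_g)^{-1}T_g^*$ has bounded first derivatives there. Write $T_g^+\omega_g^{k-1}=\sum_lb_l(g)X_l$. Because $X_j\omega_g^{k-1}=T_gX_j$, we have
$$b_l=O(|\omega_g^{k-1}|),\qquad X_jb_l=\delta_{jl}+O(|\omega_g^{k-1}|).$$
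Therefore the $\g$-valued function $F=\log-\sum_lb_l\,X_l\log$ satisfies
\begin{equation}\label{F}
|F(g)-\log g|+\sum_j|X_jF(g)|\le C|\omega_g^{k-1}|\qquad\text{on }B(e,2\delta).
\end{equation}

\emph{A chain along $\gamma$.} Fix $0<r_*<r$. Let $g_0=e$ and $r_l=\max\{R(g_l),r_*\}$. Let $g_{l+1}$ be the first later point of $\gamma$ at distance $r_l$ from $g_l$. The process stops at some $g_N$, and $d(g_N,g_*)<r$.

On a geodesic from $g_l$ to $g_{l+1}$ we have $|\omega_g^{k-1}|\le R(g_l)+Cr_l\le C'r_l$. So \eqref{F} gives $|F(g_{l+1})-F(g_l)|\le Cr_l^2$. Using also the bound for $F-\log$ at $e$, $g_N$ and $g_*$, we obtain
$$|\log g_*|\le Cr+C\sum_{l<N}r_l^2 .$$
The left side is bounded below, since $\|g_*\|=\delta$. Fixing $r$ small, we get $\sum_{l<N}r_l^2\ge c_1>0$.

\emph{The cost of one link.} Let $\gamma_l$ be the arc of $\gamma$ from $g_l$ to $g_{l+1}$. If $r_l=r_*$, then $r_l^2\le r_*\operatorname{length}(\gamma_l)$. If $r_l=R(g_l)$, put
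$$\omega'=r_l^{-k}\,\omega_{g_l}\circ\delta_{r_l},\qquad\gamma'=\delta_{1/r_l}(g_l^{-1}\gamma_l).$$
Then $|\omega'|\le C$, $\max_{n<k}|\omega'^{\,n}|=1$, and $\gamma'$ joins $e$ to a point at distance $1$. By the induction hypothesis and because $(k-\nu)\theta\le1$,
$$\mathcal L_\omega(\gamma_l)=r_l^{1+(k-\nu)\theta}\mathcal L_{\omega'}(\gamma')\ge c_2r_l^2 .$$
Summing over $l$ gives $c_1\le c_2^{-1}\mathcal L_\omega(\gamma)+r_*\operatorname{length}(\gamma)$. Let $r_*\to0$.
\end{proof}

\begin{example}\label{ex}\rm
Let $X_j=\partial_{x_j}+A_j(x_1,x_2)\partial_t$, $j=1,2$, where the $A_j$ are homogeneous polynomials of degree $s-1$, and suppose that $[X_1,X_2]=P\partial_t\ne0$. These fields generate a metabelian stratified Lie algebra of step $s$. For $n\ge2$ the layer $V_n$ is spanned by the fields $(\partial^\alpha P)\partial_t$ with $|\alpha|=n-2$, and $\ad X$ acts on it as a directional derivative. Put $z=x_1+ix_2$.

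(i) For $G_k$ we have $s=2k$ and $P=c\,(z\bar z)^{k-1}$. The complexification of $V_n$ is the part of degree $n-2$ of $\mathbb C[\partial_z,\partial_{\bar z}]/(\partial_z^k,\partial_{\bar z}^k)$. A nonzero $X\in V_1$ acts as $\alpha\partial_z+\bar\alpha\partial_{\bar z}$ with $\alpha\ne0$, and the cokernel is isomorphic to $\mathbb C[\partial_z]/(\partial_z^k)$. So for $n\ge3$ we have $[X,V_{n-1}]\ne V_n$ exactly when $n-2\le k-1$. Hence $\kappa=k+1$.

(ii) Let $P=\operatorname{Re}z^{s-2}$ with $s\ge4$. Then $\dim V_2=1$, and $V_n=\{\operatorname{Re}(\alpha z^{s-n})\partial_t:\alpha\in\mathbb C\}$ for $3\le n\le s$. Every nonzero directional derivative maps $V_{n-1}$ onto $V_n$ for $n\ge4$, while $\dim V_3=2$. Hence $\kappa=3$.
\end{example}

\section{\bf Gevrey regularity: Proof of (2) of Theorem \ref{main1}}

We prove a more precise statement, which also gives the sufficiency in Theorem \ref{main2}.

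\begin{theorem}\label{upper}
Let $\max\{2,\kappa\}\le\nu\le s$, and suppose that $V_\nu\oplus\dots\oplus V_s$ is abelian. Then $L$ is $\Gev^\sigma$-hypoelliptic for every $\sigma\ge\max\{\nu,s/2\}$.
\end{theorem}

If $\nu=s$, this follows from Theorem \ref{ABC} and Lemma \ref{harm}. So let $\nu<s$. Let $\B_r$ be the open Carnot--Carath\'eodory ball of radius $r$ about the identity of $\bar G$, and let $\B=\B_1$. Put
$$\Phi_\omega(y)=\big(|\omega_y^\nu|/|\omega|\big)^{1/(s-\nu)}\quad(\omega\ne0),\qquad\Phi_0=1 .$$
For $y\in\B$ we have $|\omega_y|\approx|\omega|$, so $\Phi_\omega\le C$ on $\B$. Proposition \ref{length} with $k=s$ and a left translation give
\begin{equation}\label{agmon}
\int_\gamma\Phi_\omega\ge c(\delta)>0
\end{equation}
for all $\omega$ and all horizontal curves $\gamma$ in $G$ that start over $\B$ and have endpoints at distance at least $\delta$.

\begin{lemma}\label{compare}
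We have $\langle\omega\rangle^{1/\sigma}\Phi_\omega(y)\le C(1+\rho(\omega_y))$ for all $\omega\in\fa^*$ and $y\in\B$.
\end{lemma}
\begin{proof}
We may assume that $\tau=|\omega|\ge1$. Write $\Phi=\Phi_\omega(y)$. If $\tau\Phi^s\le1$, then
$$\tau^{1/\sigma}\Phi\le\tau^{2/s-1/s}=\tau^{1/s}\le C\rho(\omega_y).$$
If $\tau\Phi^s\ge1$, we use $\nu\le\sigma$, $s/\sigma\le2$ and $\Phi\le C$ to get
$$\rho(\omega_y)\ge|\omega_y^\nu|^{1/\nu}=\Phi^{-1}(\tau\Phi^s)^{1/\nu}\ge\Phi^{-1}(\tau\Phi^s)^{1/\sigma}\ge c\,\tau^{1/\sigma}\Phi.\qedhere$$
\end{proof}

\subsection{The resolvent at complex frequencies}
Let $\mathcal D$ be the completion of $C_c^\infty(\B)$ in the norm $\|u\|_2+\sum_j\|\bar X_ju\|_2$. Consider $H_\zeta$ as the operator from $\mathcal D$ to its dual given by the form
$$q_\zeta(u,v)=\sum_j\big\langle\Pi_j^\zeta u,\Pi_j^{\bar\zeta}v\big\rangle .$$
Its inverse $\mathcal R(\zeta)$ is holomorphic on the open set where it exists. Operator norms below are taken on $L^2(\B)$.

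\begin{lemma}\label{resolvent}
There are $\varepsilon,C,C_1>0$ such that the following holds with $\mu(\omega)=\varepsilon\langle\omega\rangle^{1/\sigma}$.
\begin{enumerate}
\item If $\omega,\eta\in\fa^*$, $|\eta|=1$ and $0\le\mu\le\mu(\omega)$, then $\mathcal R(\omega+i\mu\eta)$ exists, and
$$\|\one_{\B_r}\mathcal R(\omega+i\mu\eta)\one_{\B_r}\|\le Ce^{C_1r\mu},\qquad0<r\le1 .$$
\item If $0<\delta<1/2$, then $\|\one_{\B_\delta}\mathcal R(\omega)\one_{\B\setminus\B_{2\delta}}\|\le Ce^{-c(\delta)\mu(\omega)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $y_1$ be the coordinate along $X_1$, so that $\bar X_1y_1=1$. Integration by parts gives $\|u\|_2\le2\|\Pi_1^\omega u\|_2$ on $\mathcal D$. With Lemmas \ref{FP} and \ref{compare} we get
\begin{equation}\label{coerc}
\|u\|_2^2+\langle\omega\rangle^{2/\sigma}\|\Phi_\omega u\|_2^2\le C_0\sum_j\|\Pi_j^\omega u\|_2^2,\qquad u\in\mathcal D .
\end{equation}
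Let $\psi$ be real and bounded on $\B$, with bounded horizontal gradient. Let $\eta\in\fa^*$, and put $\vartheta_j=\eta(A_j)+\bar X_j\psi$ and $\zeta=\omega+i\mu\eta$. Then
$$\operatorname{Re}q_\zeta(e^{-\mu\psi}u,e^{\mu\psi}u)=\sum_j\|\Pi_j^\omega u\|_2^2-\mu^2\sum_j\|\vartheta_ju\|_2^2 .$$
Suppose that $|\vartheta|\le K\Phi_\omega$ almost everywhere, that $0\le\mu\le\mu(\omega)$, and that $2C_0K^2\varepsilon^2\le1$. By \eqref{coerc} and the Lax--Milgram lemma, $\mathcal R(\zeta)$ exists and
\begin{equation}\label{conj}
\|e^{\mu\psi}\mathcal R(\zeta)e^{-\mu\psi}\|\le2C_0 .
\end{equation}
It remains to construct the weights. All curves below are horizontal curves in $G$ lying over $\B$.

(1) Cut a curve from $e$ to $(y,a)$ into arcs whose endpoints are at distance $1$, and a last arc whose endpoints are closer. Each arc changes the coordinate $a$ by a bounded amount. By \eqref{agmon} there is $K\ge1$, independent of $\omega$, with $|a|\le K\int_\gamma\Phi_\omega+K$. Therefore
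$$\psi(y)=\inf\Big\{K\int_\gamma\Phi_\omega-\eta(a):\ a\in\fa,\ \gamma\text{ joins }e\text{ to }(y,a)\Big\}$$
is finite. Translation in $a$ preserves horizontal curves and $\Phi_\omega$. By concatenating curves we see that $\psi(y)+\eta(a)$ varies by at most $K\int_\gamma\Phi_\omega$ along any curve $\gamma$. By \eqref{lift} this means that $|\vartheta|\le K\Phi_\omega$. In particular the horizontal gradient of $\psi$ is bounded independently of $\omega$ and $\eta$. So the oscillation of $\psi$ on $\B_r$ is at most $C_1r$, and \eqref{conj} gives (1).

(2) Take $\eta=0$ and $\psi(y)=-\inf\int_\gamma\Phi_\omega$, the infimum being over curves from a point over $\B_\delta$ to a point over $y$. Then $|\vartheta|\le\Phi_\omega$ and $\psi=0$ on $\B_\delta$. By \eqref{agmon}, $\psi\le-c(\delta)$ outside $\B_{2\delta}$. Apply \eqref{conj} with $\mu=\mu(\omega)$.
\end{proof}

\subsection{Estimates for harmonic functions}

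\begin{proof}[Proof of Theorem \ref{upper}]
By Lemma \ref{harm} it is enough to consider a harmonic function $u$. After a left translation and a dilation, we may assume that $u$ is harmonic near $\overline\B\times\{|a|\le1\}$, and we need only prove regularity near $e$.

Choose $\chi\in C_c^\infty(\B\times\{|a|<1\})$ equal to $1$ on $\B_{1/2}\times\{|a|\le1/2\}$, and let $f=L(\chi u)$. Fix $0<\delta<1/6$ with $3C_1\delta\le1/16$. A finite partition of unity gives $f=f_0+\sum_{l\ge1}f_l$, where the pieces are smooth and compactly supported, and
$$\operatorname{supp}f_0\subset\{y\notin\B_{2\delta}\},\qquad\operatorname{supp}f_l\subset\{y\in\B_{3\delta},\ \eta_l(a)\le-1/4\}$$
for some unit covectors $\eta_l$. Put $\tilde f_l(y,\zeta)=\int f_l(y,a')e^{-i\zeta(a')}da'$. The Fourier transform of $\chi u$ in $a$ belongs to $\mathcal D$, so $\chi u=\sum_{l\ge0}u_l$ with
$$\partial_a^\beta u_l(\cdot,a)=(2\pi)^{-\dim\fa}\int_{\fa^*}(i\omega)^\beta e^{i\omega(a)}\mathcal R(\omega)\tilde f_l(\cdot,\omega)\,d\omega .$$
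We estimate the integrand in $L^2(\B_\delta)$ for $|a|\le1/8$.

For $l=0$, Lemma \ref{resolvent}(2) bounds it by $C|\omega|^{|\beta|}e^{-c(\delta)\mu(\omega)}$.

For $l\ge1$, let $\zeta=\omega+i\mu\eta_l$ with $0\le\mu\le\mu(\omega)$. On the support of $f_l$ we have $\eta_l(a-a')\ge1/8$. Hence, for every $N$,
$$\|e^{i\zeta(a)}\tilde f_l(\cdot,\zeta)\|_2\le C_N\langle\omega\rangle^{-N}e^{-\mu/8}.$$
By Lemma \ref{resolvent}(1), the resolvent costs at most a factor $Ce^{\mu/16}$. We may therefore apply Cauchy's theorem in the component of $\omega$ along $\eta_l$ and move the contour to $\zeta=\omega+i\mu(\omega)\eta_l$. The Jacobian is bounded. On the new contour the integrand is at most $C^{|\beta|+1}\langle\omega\rangle^{|\beta|}e^{-\mu(\omega)/16}$.

Integrating in $\omega$, we obtain
\begin{equation}\label{vertical}
\sup_{|a|\le1/8}\|\partial_a^\beta u(\cdot,a)\|_{L^2(\B_\delta)}\le C^{|\beta|+1}|\beta|!^\sigma .
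\end{equation}
Let $\chi_0$ be a $\Gev^\sigma$ cutoff supported near $e$. By \eqref{vertical}, the full Fourier transform of $\chi_0u$ is $O(e^{-c|\omega|^{1/\sigma}})$, where $\omega$ is the variable dual to $a$. So a covector at $e$ that does not vanish on $\fa$ is not in $WF_\sigma(u)$. Any other nonzero covector at $e$ is nonzero on some $V_n$ with $n<\nu\le\sigma$. By Theorem \ref{ABC} it is not in $WF_\sigma(u)$ either. Hence $u\in\Gev^\sigma$ near $e$.
\end{proof}

\begin{proof}[Proof of (2) of Theorem \ref{main1}]
If $s=1$, then $L$ is elliptic. Otherwise take $\nu=\max\{\kappa,\lfloor s/2\rfloor+1\}$ in Theorem \ref{upper}. The ideal $V_\nu\oplus\dots\oplus V_s$ is abelian because $2\nu>s$.
\end{proof}

\section{\bf Irregular solutions: Proof of (1) of Theorem \ref{main1} and of Theorem \ref{main2}}

Harmonic functions on a quotient of $G$ pull back to harmonic functions on $G$. So we may pass to quotients when proving lower bounds. We treat two situations together.

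\begin{itemize}
\item[(A)] $G$ is arbitrary and $\kappa\ge2$. Put $k=\kappa$ and $w=1$. Choose a unit vector $Y\in V_1$ with $[Y,V_{k-1}]\ne V_k$. Divide $\g$ by the layers above $V_k$ and by a hyperplane of $V_k$ containing $[Y,V_{k-1}]$.
\item[(B)] $G$ is metabelian and $s>2\kappa$, so that $\kappa\ge2$ by Lemma \ref{kappa1}. Put $k=s$ and $w=2$. Choose any unit vector $Y\in V_2$, and divide $\g$ by any hyperplane of $V_s$.
\end{itemize}

We keep the notation $G$, $Q$, $p_t$ for the quotient. In both cases the last layer is $V_k=\R Z$, and
\begin{equation}\label{degenerate}
k>w,\qquad Y\in V_w,\qquad[Y,V_{k-w}]=0 .
\end{equation}
Let $\fn=V_w\oplus\dots\oplus V_k$. The covector $\phi=\langle Y,\cdot\rangle\in\fn^*$ is $\Ad(G)$-invariant, and $\phi(Z)=0$. By Lemma \ref{liouville}, the bound $\sigma\ge k/w$ follows from the next statement.

\begin{proposition}\label{exist}
There are $\tau\in\R\setminus\{0\}$ and a harmonic function $u\ne0$ on $G$ with $Zu=i\tau u$ and $\|u\|_{L^2(B(e,R))}\le Ce^{CR^w}$ for $R\ge1$.
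\end{proposition}

For a function $h$ on $\fn$ write $\hat h(\xi)=\int_\fn h(b)e^{i\xi(b)}db$. Let $h_t=p_t|_\fn$. Fix $0\le\psi\in C_c^\infty(1/2,2)$ with $\psi(1)=1$, and put
$$\mathcal K=\int_0^\infty h_t\,\frac{dt}t,\qquad f=\psi(\phi)\,\mathcal K .$$
Away from $0$, the function $\mathcal K$ is smooth, strictly positive and homogeneous of degree $-Q$. The hyperplane $\ker\phi$ has homogeneous dimension less than $Q$, so $f\in L^1(\fn)$. Moreover $\partial^\alpha\partial_Z^pf=O((1+\|b\|)^{-Q-kp})$. Integration by parts along $Z$ then shows that $\hat f$ restricts to a Schwartz function on each invariant hyperplane
$$E_\tau=\{\xi\in\fn^*:\xi(Z)=\tau\},\qquad\tau\ne0 .$$

\subsection{Operator pencils and their determinants}

\begin{lemma}\label{pencil}
If Proposition \ref{exist} is false, then $\int_\Or\hat f=0$ for every $G$-orbit $\Or\subset E_\tau$ and every $\tau\ne0$.
\end{lemma}
\begin{proof}
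\emph{Step 1: a family of representations.} Fix $\omega\in\Or$. In case (A), let $\pi$ be the irreducible unitary representation attached to $\Or$, and let $\pi_\lambda=e^{i\lambda\phi}\pi$ for $\lambda\in\R$. In case (B), use Section \ref{sec:lift} with $\nu=2$. Let $\pi_\lambda$ be the action by right translations on the functions $e^{i(\omega+\lambda\phi)(a)}v(y)$, $v\in L^2(\R^m)$. In both cases
$$H(\lambda):=d\pi_\lambda(L)=\sum_j(\Pi_j+\lambda\beta_j)^2,\qquad\Pi_j=-i\,d\pi_0(X_j).$$
The $\beta_j$ are real constants in (A), and they are the linear functions $\phi(A_j(y))$ in (B). Furthermore,
\begin{equation}\label{char}
\Theta(t,\lambda):=\Tr e^{-tH(\lambda)}=\int_\Or\hat h_t(\xi+\lambda\phi)\,d\xi .
\end{equation}
In (A) this is Kirillov's character formula \cite[Chapter 4]{CG}. In (B) the positive operator $e^{-tH(\lambda)}$ has the continuous kernel
$$\int_\fn p_t\big(\exp(-y)\exp(a)\exp(y')\big)e^{i(\omega+\lambda\phi)(a)}da,$$
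whose value on the diagonal is $\hat h_t(\omega_y+\lambda\phi)$. The map $y\mapsto\omega_y$ is a bijection onto $\Or$, because $\omega_y^{s-1}=\omega^{s-1}+\omega^s\circ\ad y$ and $s>\kappa$. This proves \eqref{char}.

We have $\hat h_t(\xi)=t^{-r/2}\hat h_1(\xi\circ\delta_{\sqrt t})$, with $r=0$ in (A) and $r=m$ in (B). Also $\rho\ge|\tau|^{1/k}$ on $E_\tau$, and $\int_\Or\rho^{-M_0}<\infty$ for some $M_0$. Since $\hat h_1$ is a Schwartz function, for all $N,M\geq0$,
\begin{equation}\label{heatbound}
\int_\Or|\partial_\lambda^N\hat h_t(\xi+\lambda\phi)|\,d\xi\le C_{N,M}\,(1+|\lambda|)^{M_0}\,t^{(wN-r-M_0)/2}(1+t)^{-M}.
\end{equation}
In particular $H(\lambda)$ is positive and invertible for real $\lambda$, and $H=H(0)$ satisfies $H^{-1}\in S^q$ for large $q$.

\emph{Step 2: $\beta_jH^{-1/2}\in S^q$ for large $q$.} This is clear in (A). In (B), the map $(\ad y)^{s-\kappa}:V_\kappa\to V_s$ is onto for $y\ne0$, by the definition of $\kappa$. The leading part of the polynomial $\omega_y^\kappa$ is $\omega^s\circ(\ad y)^{s-\kappa}/(s-\kappa)!$. Hence $|\omega_y^\kappa|\ge c|y|^{s-\kappa}$ for large $|y|$. By Lemma \ref{FP}, the operator $\langle y\rangle^{(s-\kappa)/\kappa}H^{-1/2}$ is bounded. By the Heinz inequality so is $\langle y\rangle H^{-\alpha/2}$, where $\alpha=\kappa/(s-\kappa)$. Since $s>2\kappa$ we have $\alpha<1$, and the claim follows.

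\emph{Step 3: the determinant has no zeros.} By Step 2, the form of $H(\lambda)$ is defined on $\operatorname{Dom}H^{1/2}$ for all complex $\lambda$, and
$$H^{-1/2}(H(\lambda)+z)H^{-1/2}=1+K(\lambda,z),\qquad K=\lambda K_1+\lambda^2K_2+zH^{-1},$$
with $K_1,K_2\in S^q$. Put $D(\lambda,z)=\det_q(1+K(\lambda,z))$.

Suppose that $D(\lambda,0)=0$ for some $\lambda\in\mathbb C$. Then $H(\lambda)v=0$ in the form sense for some $v\ne0$. In (A) put $u(g)=e^{i\lambda\phi(g)}\langle\pi(g)v,v'\rangle$, where $v'$ is a smooth vector with $\langle v,v'\rangle\ne0$. In (B) put $u=e^{i(\omega+\lambda\phi)(a)}v(y)$. Then $Lu=0$ and $Zu=i\tau u$. Since $|\phi|\le CR^w$ on $B(e,R)$, the function $u$ is as in Proposition \ref{exist}, contrary to our assumption.

So $D(\cdot,0)$ is an entire function without zeros, of order at most $2q$. Its logarithm is therefore a polynomial of degree at most $2q$.

\emph{Step 4: the determinant and the heat trace.} We claim that for large $N$, real $\lambda$ and $z\ge0$,
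\begin{equation}\label{logdet}
\partial_\lambda^N\log D(\lambda,z)=-\int_0^\infty e^{-tz}\,\partial_\lambda^N\Theta(t,\lambda)\,\frac{dt}t .
\end{equation}
Derivatives of order at least $2q$ annihilate the polynomial terms in \eqref{dlog}. So for large $p$,
$$\partial_z^p\log D=(-1)^{p-1}(p-1)!\,\Tr(H(\lambda)+z)^{-p}=(-1)^{p-1}\int_0^\infty t^pe^{-tz}\Theta(t,\lambda)\,\frac{dt}t .$$
By \eqref{heatbound} we may differentiate in $\lambda$. Thus the two sides of \eqref{logdet} differ by a polynomial in $z$, and it suffices to show that both tend to $0$ as $z\to+\infty$.

For the right side this follows from \eqref{heatbound}. The left side is a finite linear combination of traces of products of at least $q$ factors $(1+K)^{-1}\partial_\lambda^lK$, $l=1,2$. The positive operators $(1+K)^{-1}$ decrease in $z$. They tend strongly to $0$, because $\langle(1+K)^{-1}v,v\rangle\le z^{-1}\|H^{1/2}v\|^2$. Hence each factor tends to $0$ in $S^q$. This proves \eqref{logdet}.

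\emph{Step 5: conclusion.} By Steps 3 and 4, $\int_0^\infty\partial_\lambda^N\Theta(t,\lambda)\,dt/t=0$ for all real $\lambda$, if $N$ is large. Choose $\varphi\in\mathcal S(\R)$ with $\int\varphi(\lambda)e^{i\lambda x}d\lambda=(ix)^{-N}\psi(x)$. Then
$$\int\varphi(\lambda)\,\partial_\lambda^N\hat h_t(\xi+\lambda\phi)\,d\lambda=\widehat{\psi(\phi)h_t}(\xi).$$
Integrate this over $\Or$ and against $dt/t$. Fubini's theorem applies by \eqref{heatbound} and because $f\in L^1$. We obtain $\int_\Or\hat f=0$.
\end{proof}

\subsection{From coadjoint orbits to conjugacy classes}
The following lemma is proved by an induction of the kind used in Kirillov theory.

\begin{lemma}\label{orbital}
Let a simply connected nilpotent Lie group $N$ act by affine maps on a real affine space $E$. Suppose that the induced action on the real affine functions is unipotent. Let $F\in\mathcal S(E)$ have integral zero over every orbit. Let $v$ be a real affine function, with stabilizer $N_v$, such that $gv-v$ is never a nonzero constant. Then
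$$J_v(F):=\int_{N/N_v}\Big(\int_EF\,e^{i\,gv}\Big)dg=0 .$$
\end{lemma}
\begin{proof}
The inner integral decays rapidly in the linear part of $gv$, and $N/N_v$ is the orbit of the linear part of $v$. By Section \ref{unip}, $J_v$ is an $N$-invariant tempered distribution.

We use induction on $\dim N+\dim E$. If $\dim E=0$, then $F=0$. Otherwise there is a nonconstant affine function $\eta$ with $g\eta=\eta+\chi(g)$, where $\chi:N\to\R$ is a homomorphism.

\emph{Case 1: $\chi\ne0$.} Let $N_0=\ker\chi$. Choose a one-parameter subgroup $g_t$ with $\eta(g_t\xi)=\eta(\xi)+t$. The map $(t,\xi)\mapsto g_t\xi$ from $\R\times\{\eta=0\}$ to $E$ is a polynomial bijection with polynomial inverse. Take $\varphi\in C_c^\infty(\R)$ with integral $1$, and put
$$F_1(\xi)=\varphi(\eta(\xi))\int_\R F(g_t\xi)\,dt .$$
Then $F_1\in\mathcal S(E)$, and $F-F_1$ has integral zero along every flow line. So $F-F_1$ is the derivative along the flow of a Schwartz function, and $J_v(F)=J_v(F_1)$ by invariance.

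The integral of $F_1$ over $N_0\xi$ is a multiple of the integral of $F$ over $N\xi$, hence is zero. By induction the lemma holds for $N_0$, $F_1$ and every function in $Nv$. The orbit $Nv$ is either one $N_0$-orbit or the disjoint union of the $N_0$-orbits of $g_tv$, $t\in\R$. In both cases $J_v(F_1)=0$.

\emph{Case 2: $\chi=0$.} The slices $E^r=\{\eta=r\}$ are invariant, and $F|_{E^r}$ has integral zero over every orbit. Let
$$N'=\{g:\ gv-v\in\operatorname{span}(1,\eta)\}.$$
The map $g\mapsto gv-v$ is a homomorphism on the connected group $N'$, with kernel $N_v$. Its image is a linear subspace that contains no nonzero constant. So the image is $\{0\}$ or $\R(\eta-r_0)$ for some $r_0$.

If the image is $\{0\}$, then each $v|_{E^r}$ satisfies the hypothesis and has stabilizer $N_v$. By Fubini's theorem and induction,
$$J_v(F)=\int J_{v|_{E^r}}(F|_{E^r})\,dr=0 .$$
If the image is $\R(\eta-r_0)$, then $v|_{E^{r_0}}$ satisfies the hypothesis and has stabilizer $N'$. Integrate first over $N'/N_v\cong\R$. Fourier inversion in $\eta$ shows that $J_v(F)$ is a multiple of $J_{v|_{E^{r_0}}}(F|_{E^{r_0}})$, which is zero by induction.
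\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
Suppose that the proposition is false, and fix $\tau\ne0$. The affine functions on $E_\tau$ are the maps $\xi\mapsto\xi(b)$, $b\in\fn$, and the constants correspond to $b\in\R Z$. By \eqref{degenerate} and the grading, $[U,Y]\in\R Z$ implies $[U,Y]=0$. Since stabilizers are connected,
\begin{equation}\label{noZ}
\Ad(g)Y-Y\in\R Z\quad\Longrightarrow\quad\Ad(g)Y=Y .
\end{equation}
Thus Lemma \ref{orbital} applies to $v(\xi)=-\xi(Y)$ and $F=\hat f|_{E_\tau}$, by Lemma \ref{pencil}. Let $\mathcal C=\Ad(G)Y$. We have $\phi=1$ on $\mathcal C+\R Z$, so $f=\mathcal K$ there. By Fourier inversion on $E_\tau$, the conclusion of Lemma \ref{orbital} reads
\begin{equation}\label{vanish}
\int_{\mathcal C}\int_\R\mathcal K(b+tZ)\,e^{i\tau t}\,dt\,db=0\qquad\text{for all }\tau\ne0 .
\end{equation}

We check that this integral converges absolutely. Take a basis of $\fn$ adapted to the layers, in increasing order. No coordinate in $V_1$ is a jump coordinate of $\mathcal C$. By \eqref{noZ}, neither is the coordinate along $Z$. So $\mathcal C+\R Z$ is a graph over a coordinate subspace $\mathfrak t\subset[\g,\g]$, and $dt\,db$ is Lebesgue measure on $\mathfrak t$. At the point of this graph over $b'\in\mathfrak t$ we have $\mathcal K\le C(1+\|b'\|)^{-Q}$, because $\phi=1$. This bound is integrable, since $\mathfrak t$ has homogeneous dimension at most $Q-m$.

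We may therefore let $\tau\to0$ in \eqref{vanish}. This gives $\int_{\mathcal C}\int_\R\mathcal K(b+tZ)\,dt\,db=0$, which is impossible because $\mathcal K>0$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of (1) of Theorem \ref{main1}]
There is nothing to prove if $\kappa=1$. If $\kappa\ge2$, apply Proposition \ref{exist} in case (A) and Lemma \ref{liouville}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
If $\kappa=1$, then $G$ is abelian or a M\'etivier group, and the claimed threshold is $1$. The result follows from ellipticity in the first case, and from M\'etivier's theorem \cite{Me} and Lemma \ref{harm} in the second.

Let $\kappa\ge2$. Sufficiency is Theorem \ref{upper} with $\nu=\kappa$. Conversely, let $L$ be $\Gev^\sigma$-hypoelliptic. Then $\sigma\ge\kappa$ by Theorem \ref{main1}. If $s/2>\kappa$, then Proposition \ref{exist} in case (B) and Lemma \ref{liouville} give $\sigma\ge s/2$.
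\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $s\le2$, part (1) is contained in Theorem \ref{main2}. For $s\ge3$ it follows from Theorem \ref{main1}, because $\lfloor s/2\rfloor+1\le s-1$. Parts (2) and (3) follow from Theorem \ref{main2} and Example \ref{ex}.
\end{proof}

\end{document}
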